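\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\p}{\mathsf{P}}
\newcommand{\np}{\mathsf{NP}}
\newcommand{\qp}{\mathsf{DTIME}(n^{\mathrm{polylog}(n)})}
\newcommand{\pd}{\mathcal{P}}
\newcommand{\Opt}{\mathtt{Opt}}

\begin{document}
\title{Hardness for domination with propagation, without PCPs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The power dominating set (PDS) problem asks for the fewest nodes that
dominate a graph when a dominated node may also dominate its last
undominated neighbor. Aazami and Stilp proved that PDS has no
$2^{\log^{1-\epsilon}n}$-approximation unless $\np$ has
quasi-polynomial time algorithms. Their proof relies on the hardness of
\textsc{MinRep}, and hence on probabilistically checkable proofs (PCPs).
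We give a short, elementary proof by a direct reduction from
\textsc{Subset Sum}. The gap comes from the fact that a positive integer
below $2^m$ has fewer than $m$ prime divisors. The proof also gives a
stronger result: approximating PDS within $n^{1/6-\epsilon}$ is
$\np$-hard. The same construction works for directed acyclic graphs.
\end{abstract}

\section{Introduction}
In the \textsc{Dominating Set} problem we pick as few nodes of a graph
$G=(V,E)$ as possible so that their closed neighborhoods cover $V$. Its
approximability is well understood. On graphs with $n$ nodes the greedy
algorithm achieves a ratio of $O(\log n)$ \cite{Joh}, and this is optimal
under standard assumptions \cite{Fei}.

The \textsc{Power Dominating Set} (PDS) problem lets domination spread.
For $S\subseteq V$, the set $\pd_S$ of \emph{power dominated} nodes is
built by applying two rules for as long as possible.
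\begin{itemize}
\item[] (Rule 1) Each node of $S$, and each neighbor of such a node,
belongs to $\pd_S$.
\item[] (Rule 2) If a node of $\pd_S$ has exactly one neighbor outside
$\pd_S$, that neighbor joins $\pd_S$.
\end{itemize}
The task is to minimize $|S|$ subject to $\pd_S=V$, and we write
$\Opt(G)$ for the minimum. The problem models the placement of
measurement units in an electric power network \cite{BMBA,HHHH}.

For example, any single node power dominates a path, however long. On the
other hand, if Rule~1 misses two nodes that have the same neighbors, then
Rule~2 never reaches either of them. Our gadgets use only these two
effects.

Propagation makes the problem much harder to approximate, as the main
theorem of Aazami and Stilp shows.

\begin{theorem}[Theorem 2.2 in \cite{AS}]\label{thm:AS}
Let $\epsilon>0$ be fixed. If PDS has a polynomial time approximation
algorithm with ratio $2^{\log^{1-\epsilon}n}$, then $\np\subseteq\qp$.
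\end{theorem}

Our aim is to prove this theorem without starting from any other
inapproximability result.

\subsection{Previous literature}
Haynes et al.\ \cite{HHHH} proved that PDS is $\np$-hard on bipartite
graphs, and Liao and Lee \cite{LL} and Guo et al.\ \cite{GNR} did so for
split graphs. The reductions of Kneis et al.\ \cite{KMRR} and Guo et al.\
carry the logarithmic hardness of \textsc{Dominating Set} over to PDS.
Aazami and Stilp \cite{AS} proved Theorem~\ref{thm:AS} by a reduction from
\textsc{MinRep}, and used a second gadget to prove its analogue for
directed acyclic graphs. Their reductions are short, but they only
transfer a gap that \textsc{MinRep} already has \cite{Kor}. The standard
proof of that gap uses the PCP theorem \cite{ArS,ALMSS} and the parallel
repetition theorem \cite{Raz}.

Bl\"asius and G\"ottlicher \cite{BG} showed that PDS can simulate monotone
circuits, and deduced that it is $\mathsf{W[P]}$-complete; see also
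G\"ottlicher et al.\ \cite{GHN}. This links PDS to the problem of finding
a minimum weight satisfying assignment of a monotone circuit. That problem
is hard to approximate within $2^{\log^{1-o(1)}n}$ \cite{ABMP,DS}, again
by way of PCPs. Umans \cite{Uma} obtained a polynomial factor for a
different version, in which the circuit may contain negations and is only
promised to compute a monotone function. Guruswami et al.\ \cite{GLRZ}
give a recent account of these results.

The closest precedent for our method is due to Marx \cite{Mar}, who
created a gap for monotone circuits without PCPs. He runs one test for
each function in a hash family, and argues that some function is injective
on any given small solution. His circuit has size exponential in the
optimum, so it yields hardness in the parameterized sense.

\subsection{Our contributions}
We create the gap directly and in polynomial time, by hashing the states
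of the textbook dynamic program for \textsc{Subset Sum}.
\begin{itemize}
\item We give a complete proof of Theorem~\ref{thm:AS} from two classical
facts: the $\np$-completeness of \textsc{Subset Sum} and Chebyshev's bound
on the $k$th prime. It uses no PCP, no parallel repetition, and no gap
amplification step.
\item The proof raises the hardness ratio to $n^{1/6-\epsilon}$ and
weakens the assumption to $\p\ne\np$. We know of no earlier proof that PDS
is $\np$-hard to approximate within a polynomial factor.
\item One construction covers bipartite graphs, split graphs, and directed
acyclic graphs.
\end{itemize}

Besides Marx's use of a hash family, we borrow several devices. Residues
modulo primes are the fingerprints of Karp and Rabin \cite{KR}, and the
count in Step~1 below is a Johnson-type bound for Chinese remainder codes
(cf.\ \cite{GRS}). A hub node and repeated gadgets attached to common
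nodes appear in \cite{AS}. One-way implication gadgets, and a final step
that dominates the leftover nodes, appear in \cite{BG,GHN}. The set that
blocks propagation in Step~4 is known as a \emph{fort}; see \cite{Boz}.

\section{PDS in Undirected Graphs}
Section~\ref{sec:ss} introduces \textsc{Subset Sum} and a counting lemma.
Section~\ref{sec:red} contains the reduction and its analysis.

\subsection{The \textsc{Subset Sum} problem}\label{sec:ss}
An instance of \textsc{Subset Sum} consists of nonnegative integers
$a_1,\dots,a_m$ and $t$, written in binary. It is a \emph{yes-instance} if
$t=\sum_{i\in I}a_i$ for some $I\subseteq\{1,\dots,m\}$, and a
\emph{no-instance} otherwise.

\begin{theorem}[Karp \cite{Kar}]
\textsc{Subset Sum} is $\np$-complete.
\end{theorem}

By appending zeros to the list, we may assume that $t$ and $\sum_i a_i$
are less than $2^m$, and that $m$ exceeds any given constant. For a set
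$Z$ of integers, let $Z\bmod r$ be the set of its residues modulo $r$. We
say that $r$ \emph{separates} $Z$ if $|Z\bmod r|=|Z|$.

\begin{lemma}\label{lem:hash}
Every $Z\subseteq\{0,\dots,2^m-1\}$ satisfies
\[
\sum_{r\text{ prime}}\bigl(|Z|-|Z\bmod r|\bigr)\le m|Z|^2/2 .
\]
In particular, at most $m|Z|^2/2$ primes fail to separate $Z$.
\end{lemma}
\begin{proof}
The term for $r$ is at most the number of choices of $s<s'$ in $Z$ such
that $r$ divides $s'-s$. There are at most $|Z|^2/2$ choices of $s<s'$ in
all, and each difference has fewer than $m$ prime divisors.
\end{proof}

\subsection{The reduction to PDS}\label{sec:red}
\begin{theorem}\label{thm:main}
Let $0<\epsilon<1/6$ be fixed. If PDS has a polynomial time approximation
algorithm with ratio $n^{1/6-\epsilon}$, then $\p=\np$.
\end{theorem}

This implies Theorem~\ref{thm:AS}, because for every fixed $\epsilon>0$ we
have $2^{\log^{1-\epsilon}n}\le n^{1/7}$ once $n$ is large.

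\medskip
\noindent{\bf The reduction:} We are given a \textsc{Subset Sum} instance
and a positive integer $g$, to be chosen later. Let $Q$ be the set of the
first $mg$ primes, and let $P$ be the set of the first $3m^3g^2$ primes.
The graph $G$ is built as follows.
\begin{enumerate}
\item For each $q\in Q$ and each residue $s$ modulo $q$, create a
\emph{selector} node $x(q,s)$.
\item For each $p\in P$, create a gadget $G_p$ on new nodes.
\begin{enumerate}
\item For all $q\in Q$ and $0\le j\le m$, the gadget has the following
disjoint \emph{pairs} of nodes, one pair for each residue $s$:
\[
M(q,s)\ \ (s\bmod q),\qquad
C_j(q,s)\ \ (s\bmod p),\qquad
R_j(q,s)\ \ (s\bmod pq).
\]
Here and in $x(q,s)$, an integer $s$ stands for its residue with respect
to the stated modulus. Join both nodes of $M(q,s)$ to the selector
$x(q,s)$.
\item List the following \emph{implications} between pairs, for all
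$q\in Q$, $0\le j<m$, $e\in\{0,a_{j+1}\}$, and residues $s$ modulo $pq$:
\begin{align}
\text{(no premise)}&\ \Rightarrow\ R_0(q,0),\tag{I1}\\
R_j(q,s)\text{ and }M(q,s)&\ \Rightarrow\ C_j(q,s),\tag{I2}\\
R_j(q,s)\text{ and all }C_j(q',s),\ q'\in Q
  &\ \Rightarrow\ R_{j+1}(q,s+e),\tag{I3}\\
R_m(2,t)&\ \Rightarrow\ F\quad\text{for each other pair $F$ of $G_p$}.
  \tag{I4}
\end{align}
\item For each implication and each of the two nodes $v$ of its
conclusion, add to $G_p$ an \emph{implication node} adjacent to $v$ and to
both nodes of every premise.
\end{enumerate}
\item Add a node $w^*$ adjacent to all selectors and all implication
nodes.
\end{enumerate}

Informally, a solution marks an integer $s$ by picking $x(q,s)$ for every
$q\in Q$. Each gadget runs the dynamic program for \textsc{Subset Sum},
but extends only marked partial sums. The pair $R_j(q,s)$ says that the
sum $s$ is reached after $j$ items, and $C_j(q,s)$ says that its mark has
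been checked modulo $q$. The gadget $G_p$ can be fooled if two sums agree
modulo $p$. However, a small solution marks few integers, and so it cannot
fool every gadget.

Lemma~\ref{lem:gap} below shows that $\Opt(G)\le m^2g+1$ for a
yes-instance and $\Opt(G)\ge mg^2/2$ for a no-instance. Let us first see
that this proves Theorem~\ref{thm:main}. The gadget $G_p$ has
$O(mp\sum_{q\in Q}q)$ nodes. By Chebyshev's bound the $k$th prime is
$O(k\log k)$ \cite[Theorem 9]{HW}, so the number of nodes of $G$ is
\[
n=O\Bigl(m\sum_{p\in P}p\sum_{q\in Q}q\Bigr)
 =O\bigl(m^9g^6\log^2(mg)\bigr).
\]
Take $g=m^c$ with $c=\lceil1/\epsilon\rceil$. Then $G$ can be built in
polynomial time. For large $m$ we have $n\le m^{6c+10}$, and hence
$n^{1/6-\epsilon}\le m^{c-4}=g/m^4$. On a yes-instance, an algorithm with
this ratio returns at most $(g/m^4)(m^2g+1)<mg^2/2$ nodes, which is
impossible on a no-instance. It therefore decides \textsc{Subset Sum}.

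\begin{lemma}\label{lem:gap}
For a yes-instance, $\Opt(G)\le m^2g+1$. For a no-instance,
$\Opt(G)\ge mg^2/2$.
\end{lemma}
\begin{proof}
A yes-instance has partial sums $0=s_0,s_1,\dots,s_m=t$ with
$s_{j+1}-s_j\in\{0,a_{j+1}\}$. Let
\[
S=\{w^*\}\cup\{x(q,s_j): q\in Q,\ 0\le j<m\},
\]
so that $|S|\le m^2g+1$. Rule~1 power dominates $w^*$, all selectors, all
implication nodes, and the pairs $M(q,s_j)$ with $j<m$ in every gadget.
Once the premises of an implication are power dominated, Rule~2 at its two
implication nodes power dominates its conclusion. Thus, in each gadget,
(I1) gives $R_0(q,s_0)$ for all $q$. If $j<m$ and we have $R_j(q,s_j)$ for
all $q$, then (I2) gives $C_j(q,s_j)$ for all $q$, and (I3) gives
$R_{j+1}(q,s_{j+1})$ for all $q$. We arrive at $R_m(2,t)$, and (I4) gives
every remaining pair. Hence $\pd_S=V(G)$.

Now take a no-instance and any $S\subseteq V(G)$ with $|S|<mg^2/2$. We
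find a gadget that $S$ does not power dominate.

\smallskip
\noindent\emph{Step 1: few integers are marked.} Let
\[
W=\bigl\{s\in\{0,\dots,2^m-1\}: x(q,s)\in S\text{ for all }q\in Q\bigr\}.
\]
If $W$ had a subset $Y$ of size $g$, then Lemma~\ref{lem:hash} would give
\[
|S|\ \ge\ \sum_{q\in Q}|Y\bmod q|\ \ge\ g|Q|-mg^2/2\ =\ mg^2/2 .
\]
So $|W|\le g-1$.

\smallskip
\noindent\emph{Step 2: choosing the gadget.} Define
\[
D_0=\{0\},\qquad
D_{j+1}=\bigl\{s+e: s\in D_j\cap W,\ e\in\{0,a_{j+1}\}\bigr\}
\quad(0\le j<m).
\]
The elements of $D_j$ are subset sums of $a_1,\dots,a_j$. Hence they are
less than $2^m$, and $t\notin D_m$. The set
$Z=\{t\}\cup D_0\cup\dots\cup D_m$ has at most $2+2m|W|\le 2mg$ elements.
By Lemma~\ref{lem:hash}, at most $2m^3g^2$ primes fail to separate $Z$.
The gadgets are disjoint, so fewer than $mg^2/2$ of them meet $S$. Since
$|P|=3m^3g^2$, we can fix $p\in P$ such that $p$ separates $Z$ and $G_p$
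contains no node of $S$.

\smallskip
\noindent\emph{Step 3: this gadget is not fooled.} Call the following
pairs of $G_p$ \emph{true}, and call its other pairs \emph{false}:
\begin{itemize}
\item $M(q,s)$, where $x(q,s)\in S$;
\item $R_j(q,s)$, where $s\in D_j$;
\item $C_j(q,s)$, where $s\in D_j$ and $x(q,s)\in S$.
\end{itemize}
The pair $R_m(2,t)$ is false, because no element of $D_m$ is congruent to
$t$ modulo $p$.

We claim that an implication whose premises are all true has a true
conclusion. This holds for (I1) since $0\in D_0$, and for (I4) since its
premise is false. In (I2) and (I3) the premise $R_j(q,s)$ is true, so we
may represent the residue $s$ modulo $pq$ by an integer $s\in D_j$. The
claim for (I2) now holds by definition. In (I3), for each $q'\in Q$ the
true premise $C_j(q',s)$ provides an integer $s'\in D_j$ with
$s'\equiv s\pmod p$ and $x(q',s')\in S$. As $p$ separates $Z$, each such
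$s'$ equals $s$. Therefore $s\in W$, so $s+e\in D_{j+1}$ and the
conclusion is true.

\smallskip
\noindent\emph{Step 4: false pairs are never power dominated.} Let $U$ be
the union of the false pairs, which is nonempty. Only selectors and
implication nodes of $G_p$ have neighbors in $U$. A selector with a
neighbor in $U$ is adjacent to both nodes of a false pair $M(q,s)$, and so
it is not in $S$. An implication node with a neighbor in $U$ has a false
premise or a false conclusion. By Step~3 it has a false premise in either
case, and it is adjacent to both nodes of that premise. Since $S$ avoids
$G_p$, we have shown:
\begin{itemize}
\item[(a)] no node of $S$ lies in $U$ or has a neighbor in $U$;
\item[(b)] no node of $G$ has exactly one neighbor in $U$.
\end{itemize}
By (a), Rule~1 puts no node of $U$ into $\pd_S$. By (b), Rule~2 cannot
insert the first one. Hence $\pd_S\ne V(G)$.
\end{proof}

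The graph $G$ is bipartite, with the selectors and implication nodes on
one side. If we turn this side together with $w^*$ into a clique, we get a
split graph. The proof is unaffected, since $w^*$ dominates the whole
clique and no new edge meets $U$. So Theorem~\ref{thm:main} holds for
bipartite graphs and for split graphs.

\section{PDS in Directed Graphs}
Aazami and Stilp also introduced a directed version of the problem, and
proved the analogue of Theorem~\ref{thm:AS} for directed acyclic graphs.
Our construction gives this result with no new gadget.

\begin{definition}[\textsc{Directed PDS} \cite{AS}]
In a directed graph, define $\pd_S$ by Rules~1 and~2 with ``neighbor''
replaced by ``out-neighbor''. \textsc{Directed PDS} asks for a smallest
$S$ such that $\pd_S$ contains every node.
\end{definition}

\begin{theorem}
Let $0<\epsilon<1/6$ be fixed. If \textsc{Directed PDS} on directed
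acyclic graphs has a polynomial time approximation algorithm with ratio
$n^{1/6-\epsilon}$, then $\p=\np$.
\end{theorem}

\noindent{\bf The reduction:} Take the bipartite graph $G$ of
Section~\ref{sec:red}. Direct the edges at $w^*$ away from $w^*$, and
direct every other edge toward its end that lies in a pair. Then $w^*$ is
a source and all nodes in pairs are sinks, so the graph is acyclic.

\begin{proof}
It suffices to check that Lemma~\ref{lem:gap} still holds. For a
yes-instance, we applied Rule~1 from $w^*$ to its neighbors and from
selectors to pairs, and Rule~2 from implication nodes to pairs. All of
these steps follow the directions of the edges and remain valid. For a
no-instance, every edge that meets $U$ points into $U$, so (a) and (b)
hold for out-neighbors.
\end{proof}

\section{Conclusions}
We derived the hardness of approximating PDS and \textsc{Directed PDS}
directly from \textsc{Subset Sum}. The argument uses long chains of
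propagation to carry out a computation. It does not reprove the hardness
of \textsc{MinRep}, which has no such chains.

The argument does apply to monotone circuits of unbounded depth and
fan-in. Identify $M(q,s)$ with an input $x(q,s)$. Read every other pair as
an OR, over the implications (I1)--(I3) that conclude it, of the AND of
their premises. Let the output be the AND of $R_m(2,t)$ over all gadgets.
The proof of Lemma~\ref{lem:gap}, without Step~4, shows that the minimum
weight of a satisfying assignment is at most $m^2g$ for a yes-instance and
at least $mg^2/2$ for a no-instance. So this weight is $\np$-hard to
approximate within $N^{1/6-\epsilon}$, where $N$ counts gates and inputs.

We have not tried to optimize the exponent $1/6$. Aazami and Stilp
\cite{AS} give an $O(n/\log n)$-approximation algorithm for PDS, and we
leave open whether the hardness ratio can be raised to $n^{1-\epsilon}$.

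\begin{thebibliography}{99}
\small
\bibitem{AS} A. Aazami and M.~D. Stilp. Approximation algorithms and
hardness for domination with propagation. arXiv:0710.2139, 2007.

\bibitem{ABMP} M. Alekhnovich, S. Buss, S. Moran, and T. Pitassi. Minimum
propositional proof length is NP-hard to linearly approximate.
\emph{J. Symbolic Logic} 66 (2001), 171--191.

\bibitem{ALMSS} S. Arora, C. Lund, R. Motwani, M. Sudan, and M. Szegedy.
Proof verification and the hardness of approximation problems.
\emph{J. ACM} 45 (1998), 501--555.

\bibitem{ArS} S. Arora and S. Safra. Probabilistic checking of proofs: a
new characterization of NP. \emph{J. ACM} 45 (1998), 70--122.

\bibitem{BMBA} T.~L. Baldwin, L. Mili, M.~B. Boisen, and R. Adapa. Power
system observability with minimal phasor measurement placement.
\emph{IEEE Trans. Power Systems} 8 (1993), 707--715.

\bibitem{BG} T. Bl\"asius and M. G\"ottlicher. An efficient algorithm for
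power dominating set. \emph{Algorithmica},
doi:10.1007/s00453-024-01283-8; arXiv:2306.09870.

\bibitem{Boz} C. Bozeman, B. Brimkov, C. Erickson, D. Ferrero, M. Flagg,
and L. Hogben. Restricted power domination and zero forcing problems.
\emph{J. Comb. Optim.} 37 (2019), 935--956.

\bibitem{DS} I. Dinur and S. Safra. On the hardness of approximating
label-cover. \emph{Inform. Process. Lett.} 89 (2004), 247--254.

\bibitem{Fei} U. Feige. A threshold of $\ln n$ for approximating set
cover. \emph{J. ACM} 45 (1998), 634--652.

\bibitem{GRS} O. Goldreich, D. Ron, and M. Sudan. Chinese remaindering
with errors. \emph{IEEE Trans. Inform. Theory} 46 (2000), 1330--1338.

\bibitem{GHN} M. G\"ottlicher, L. Hofmann, and C. Niederbudde. From FPT to
W[P]: classifying zero forcing, power domination and their variants.
arXiv:2609.29966, 2026.

\bibitem{GNR} J. Guo, R. Niedermeier, and D. Raible. Improved algorithms
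and complexity results for power domination in graphs.
\emph{Algorithmica} 52 (2008), 177--202.

\bibitem{GLRZ} V. Guruswami, B. Lin, X. Ren, and X. Zheng. On the
approximability of parameterized minimum monotone satisfying assignment.
arXiv:2607.06852, 2026.

\bibitem{HW} G.~H. Hardy and E.~M. Wright. \emph{An Introduction to the
Theory of Numbers}, 5th ed. Oxford University Press, 1979.

\bibitem{HHHH} T.~W. Haynes, S.~M. Hedetniemi, S.~T. Hedetniemi, and
M.~A. Henning. Domination in graphs applied to electric power networks.
\emph{SIAM J. Discrete Math.} 15 (2002), 519--529.

\bibitem{Joh} D.~S. Johnson. Approximation algorithms for combinatorial
problems. \emph{J. Comput. System Sci.} 9 (1974), 256--278.

\bibitem{Kar} R.~M. Karp. Reducibility among combinatorial problems. In
\emph{Complexity of Computer Computations}, Plenum, 1972, 85--103.

\bibitem{KR} R.~M. Karp and M.~O. Rabin. Efficient randomized
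pattern-matching algorithms. \emph{IBM J. Res. Develop.} 31 (1987),
249--260.

\bibitem{KMRR} J. Kneis, D. M\"olle, S. Richter, and P. Rossmanith.
Parameterized power domination complexity. \emph{Inform. Process. Lett.}
98 (2006), 145--149.

\bibitem{Kor} G. Kortsarz. On the hardness of approximating spanners.
\emph{Algorithmica} 30 (2001), 432--450.

\bibitem{LL} C.-S. Liao and D.-T. Lee. Power domination problem in graphs.
In \emph{Proc. COCOON 2005}, LNCS 3595, 818--828.

\bibitem{Mar} D. Marx. Completely inapproximable monotone and antimonotone
parameterized problems. \emph{J. Comput. System Sci.} 79 (2013), 144--151;
arXiv:1711.03886.

\bibitem{Raz} R. Raz. A parallel repetition theorem.
\emph{SIAM J. Comput.} 27 (1998), 763--803.

\bibitem{Uma} C. Umans. Hardness of approximating $\Sigma_2^p$
minimization problems. In \emph{Proc. 40th FOCS}, 1999, 465--474.
\end{thebibliography}
\end{document}
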